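\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,float,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\innp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{tr}

\title{Projection-free Optimization over Polytopes\\ with Almost Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
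\maketitle

\begin{abstract}
Methods that access a polytope through a linear minimization oracle have had to choose between small memory and a polynomial number of oracle calls. We show that both can be achieved at once. For a polytope in $\rr^n$ with $b$-bit vertices and any fixed $\alpha>0$, a randomized algorithm computes Euclidean projections to accuracy $2^{-b}$ with $\mathrm{poly}(n,b)$ calls and $O((nb)^{1+\alpha})$ bits of memory, little more than the size of one vertex. Generalized self-concordant functions can therefore be minimized to high accuracy in almost linear memory, with no dependence on the pyramidal width. The bounds for projection also hold for minimizing any polyhedral convex function from a first-order oracle, and for submodular function minimization. The main tool is a geometric theorem: the edges of a polytope that are exposed by objectives from a few low-dimensional subspaces suffice to round it.
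\end{abstract}

\section{Introduction}

We study the problem
\begin{equation}\label{prob:main}
\min_{x\in\cx} f(x),
\end{equation}
where $f$ is generalized self-concordant and the polytope $\cx\subset\rr^n$ is available only through a Linear Minimization Oracle (LMO). Two resources limit the size of the instances that can be solved: oracle calls and memory.

The Frank-Wolfe (FW) algorithm \cite{FW} stores a constant number of vectors. Carderera, Besan\c{c}on and Pokutta \cite{CBP} showed that a monotone variant of it solves Problem~\eqref{prob:main} with $O(1/\varepsilon)$ calls. They also proved linear convergence for two active-set variants, and noted that the quadratic memory of an active set is an obstacle at large scale. Those linear rates contain the factor $(D/\delta)^2$, where $D$ is the diameter and $\delta$ the pyramidal width of $\cx$. This factor can be exponential in $n$ even for $0/1$ polytopes \cite{RS}. Cutting-plane methods remove it, but they maintain an $n\times n$ matrix. We show that a polynomial bound does not require quadratic memory.

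\subsection{Related work}

Linear rates over polytopes are known for away-step and fully corrective methods \cite{LJ} and for blended pairwise steps \cite{TTP}; see \cite{PW} for recent work on the geometric constants involved. An active set can be pruned to $n+1$ vertices \cite{BS}, which still amounts to order $n^2$ numbers. Decomposition-invariant methods \cite{GM,Garber} need only linear memory, but they must optimize over prescribed faces of $\cx$, and their rates depend on its structure. Wolfe's minimum-norm-point method also keeps an active set. It has a pseudo-polynomial bound for submodular minimization \cite{CJK}, and can take exponentially many steps on general polytopes \cite{DHR}. Polynomial bounds for all polytopes come from cutting planes \cite{GLS,BV,LSW}.

An LMO is a first-order oracle for the support function of $\cx$. Our question is therefore part of the open problem of Woodworth and Srebro \cite{WS}, who asked how far the memory of convex optimization can be reduced below quadratic while the number of calls stays polynomial. Subquadratic memory is known to rule out the optimal, nearly linear number of calls \cite{MSSV,BZJ1,CP}. For feasibility problems with a separation oracle, Blanchard \cite{Blanchard} proved that almost linear memory forces a number of calls polynomial in $1/\varepsilon$. The best upper bound that we know of is given by the recursive cutting-plane method \cite{BZJ2}. It saves a factor $p$ in memory and raises the number of calls to roughly its $p$-th power, so with polynomially many calls it saves only a constant factor. Linear systems, in contrast, can be solved in polynomial time and linear space \cite{LNY}.

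\subsection{Contribution}

Table~\ref{tab:results} compares our guarantees with earlier ones.

\paragraph{Polynomially many calls in almost linear memory}
Any polyhedral convex function with $b$-bit pieces can be minimized with $\mathrm{poly}(n,b)$ first-order calls and $O((nb)^{1+\alpha})$ bits (Theorem~\ref{th:polyhedral}). There may be exponentially many pieces. To our knowledge, no polynomial bound was known even with $n^{1.99}\mathrm{poly}(b)$ bits. For polyhedral functions, this answers the question of \cite{WS} described above, up to the arbitrarily small exponent $\alpha$.

\paragraph{Consequences for linear minimization oracles}
The same bounds hold for projecting onto a polytope given by an LMO (Theorem~\ref{th:projection}) and for submodular minimization (Corollary~\ref{cor:sfm}). For Problem~\eqref{prob:main}, they remove the active set from the guarantee of \cite{CBP} and replace $(D/\delta)^2$ by a polynomial (Theorem~\ref{th:gsc}).

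\paragraph{Rounding a polytope from a few subspaces}
Instead of storing a preconditioner, we store LMO queries whose answers determine one. Queries from a common low-dimensional subspace have short descriptions. Theorem~\ref{th:edges} shows that a single random subspace of small dimension exposes edges in a constant fraction of the directions that are still missing.

\medskip
These are complexity results. The degree of our polynomial grows exponentially in $1/\alpha$, and we do not propose the algorithm for practical use.

\begin{table}[H]\centering\footnotesize
\begin{tabular}{llll}
\toprule
\textbf{Algorithm} & \textbf{LMO calls} & \textbf{Memory (bits)} & \textbf{Reference}\\
\midrule
Frank-Wolfe & $2^{O(b)}$ & $s$ & \cite{FW,CBP}\\
Away-step, blended pairwise & $O((D/\delta)^2\,b)$ & $ns$ & \cite{LJ,BS,TTP,CBP}\\
Cutting planes & $\mathrm{poly}(s)$ & $ns$ & \cite{GLS,LSW}\\
Recursive cutting planes & $O(s/p)^p$ & $ns/p$ & \cite{BZJ2}\\
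Algorithm~\ref{alg:centers} & $\mathrm{poly}(s)$ & $s^{1+\alpha}$ & \textbf{This work}\\
\bottomrule
\end{tabular}
\caption{Cost of projecting, to accuracy $2^{-b}$, onto a polytope with $b$-bit vertices. Here $s=nb$ is the size of one vertex. Constant and logarithmic factors in the memory are omitted.}\label{tab:results}
\end{table}

\subsection{Preliminaries and Notation}

We write $\norm{\cdot}$ for the Euclidean and operator norms, $\norm{\cdot}_F$ for the Frobenius norm, and $\norm{z}_M^2=z^\top Mz$. Let $n\ge2$ and $b\ge\log_2n$ be integers. Fix $\alpha\in(0,1)$ and set
\[
s=nb,\qquad k=\lceil s^{\alpha/3}\rceil .
\]
Constants may depend on $\alpha$. A quantity is \emph{polynomial} if it is at most $s^{O(1)}$. A rational number is \emph{short} if its numerator and denominator have $O(b)$ bits. \emph{Rounding} a number means keeping $O(b)$ binary digits after the point. By increasing $b$, we assume that $s$ exceeds a suitable constant. We use the following oracles.
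\begin{enumerate}
\item \textbf{Linear Minimization Oracle (LMO):} maps $c\in\rr^n$ to a vertex of $\cx$ that minimizes $\innp{c,\cdot}$.
\item \textbf{First-Order Oracle (FOO):} maps $x\in\mathrm{dom}(f)$ to $\nabla f(x)$.
\item \textbf{Piece Oracle (PO):} for $\Phi(y)=\max_{(a,a_0)\in\mathcal A}(\innp{a,y}+a_0)$, maps $y$ to a pair that attains the maximum. This is a first-order oracle for $\Phi$.
\end{enumerate}
Ties may be broken arbitrarily, but a repeated query receives the same answer. As in \cite{WS,MSSV}, an algorithm uses $m$ bits of memory if all that it retains from one oracle call to the next is a string of $m$ bits. Fresh randomness is free, but random bits that are used again must be stored.

A \emph{polyhedral norm} is a function $N(z)=\max_{v\in\cv}\innp{v,z}$, where $\cv=-\cv$ is finite and spans $\rr^n$. Its oracle returns a maximizer $v(z)\in\cv$, and $N^*$ denotes the dual norm. By John's theorem, there are linear coordinates in which
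\begin{equation}\label{eq:john}
\norm{z}\le N(z)\le\sqrt n\,\norm{z}.
\end{equation}
We call them \emph{John coordinates}. They are used only in the analysis.

\begin{definition}[Sketch]
A \emph{sketch} for $N$ is a list of $n\times k$ matrices $Z$, called \emph{blocks}, each with a list of triples $(u^-,u^+,\omega)\in\rr^k\times\rr^k\times\rr_{+}$. All numbers are short. The sketch represents the matrix
\[
M=\sum\omega\,dd^\top,\qquad d=v(Zu^+)-v(Zu^-),
\]
where the sum runs over all triples. Any entry of $M$ can be recomputed to $O(b)$ digits by calling the oracle.
\end{definition}

\section{Sketching Polyhedral Norms}

In this section we construct a small sketch whose matrix approximates $N$ within a fixed polynomial factor. The construction keeps a matrix $S\succ0$ that records the directions found so far. It draws new blocks from the distribution $\cd_S$ on $\rr^{n\times k}$ with density proportional to $\exp(-V)$, where
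\begin{equation}\label{eq:V}
V(Z)=k\,\E_uN(Zu)+\tfrac12\tr(Z^\top SZ)
\end{equation}
and $u$ is uniform on the unit sphere of $\rr^k$. Given a block, Algorithm~\ref{alg:edge} uses bisection to find a point of its column space where the answer of the oracle changes.

\begin{algorithm}[H]\footnotesize
\caption{\texttt{Edge}$(Z)$}\label{alg:edge}
\begin{algorithmic}[1]
\State Draw a uniform orthonormal pair $u,w\in\rr^k$ and a uniform $\zeta\in[-s^4,s^4]$, and round them
\State $t^-\gets-1$, $t^+\gets1$
\For{$O(b)$ steps}
\State $t\gets(t^-+t^+)/2$
\State \textbf{if} $\innp{v(Z(u+tw)),Zw}\le\zeta$ \textbf{then} $t^-\gets t$ \textbf{else} $t^+\gets t$
\EndFor
\State \Return $u^\pm=u+t^\pm w$ and $d=v(Zu^+)-v(Zu^-)$
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:sketch} keeps a block only if it supplies many new directions. It runs in $J=\lceil3/\alpha\rceil+1$ phases, with parameters $U_0=1$ and
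\[
\Gamma_i=2s^{26}U_{i-1},\qquad U_i=2\Gamma_iU_{i-1},\qquad
\omega_i=\Gamma_i/s^6=s^7\sqrt{U_i},\qquad r_i=n/k^i,\qquad q_i=\lceil r_i/(4\Lambda)\rceil .
\]
The constant $\Lambda$ is supplied by Theorem~\ref{th:edges}. Note that $r_J<1$. We set $\kappa_0=\sqrt{U_J}$, which is polynomial and depends only on $s$ and $\alpha$.

\begin{algorithm}[H]\footnotesize
\caption{\texttt{Sketch}$(N)$}\label{alg:sketch}
\begin{algorithmic}[1]
\Require Polyhedral norm $N$ with $\norm z\le N(z)\le\kappa\norm z$, where $\kappa$ is polynomial and $\cv$ has short coordinates
\State $S\gets I/(2s^4\Gamma_1\cdots\Gamma_J)$
\For{$i=1$ \textbf{to} $J$}
\State $S\gets\Gamma_iS$
\For{polynomially many \emph{trials}}
\State Draw $Z$ from $\cd_S$ up to total variation $s^{-2}$ and round it; $S'\gets S$
\For{polynomially many steps, stopping once $q_i$ directions are accepted}
\State $(u^\pm,d)\gets\texttt{Edge}(Z)$; skip this step if $d=0$
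\State Scale $d$ by a power of two so that $1/s\le N^*(d)\le1/\sqrt n$ \label{line:scale}
\If{$\omega_i\,d^\top(S')^{-1}d$, computed with relative error at most $1/10$, is at least $3/2$} \label{line:test}
\State Accept $d$: $S'\gets S'+\omega_idd^\top$
\EndIf
\EndFor
\State \textbf{if} $q_i$ directions were accepted \textbf{then} $S\gets S'$ and keep $Z$ \textbf{else} forget the trial
\EndFor
\EndFor
\State \Return $M=S-I/(2s^4)$
\end{algorithmic}
\end{algorithm}

The matrices $S$ and $S'$ are never written down. Each is held as a multiple of the identity plus a sketch, and the last line removes the multiple of the identity.

\subsection{Edges seen from a random subspace}

We need two classical facts.

\begin{proposition}[Brascamp and Lieb \cite{BL}]\label{prop:bl}
Let $z$ have density proportional to $\exp(-V)$, where $V$ is $C^2$ and $\nabla^2V\succ0$. Then $\mathrm{Cov}(z)\preceq\E[\nabla^2V(z)^{-1}]$.
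\end{proposition}

\begin{proposition}[Funk--Hecke formula, see \cite{Groemer}]\label{prop:fh}
Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$ on the unit sphere of $\rr^k$, $k\ge3$. The spherical Laplacian acts on $\mathcal H_j$ as $-j(j+k-2)$. Let $P_j$ be the corresponding Gegenbauer polynomial, with $P_j(1)=1$, and let $t$ be the first coordinate of a uniform unit vector. For $F\in\mathcal H_j$, a unit vector $w$ and a bounded function $p$,
\[
\E_{u\perp w}F(u)=P_j(0)F(w),\qquad \E_u[p(\innp{u,w})F(u)]=\E[p(t)P_j(t)]\,F(w).
\]
Moreover $\E P_j(t)^2=1/\dim\mathcal H_j\le\binom{j+k-2}{j}^{-1}$. Finally, $P_j(0)=0$ for odd $j$, and $|P_j(0)|=\prod_{i<j,\ i\text{ odd}}\frac{i}{i+k-2}$ for even $j$.
\end{proposition}

Since $i/(i+k-2)$ increases with $i$, the last formula also gives $P_j(0)^2\le\binom{j+k-2}{j}^{-1}$.

We now work in John coordinates. For an orthonormal pair $u,w\in\rr^k$, put $u_\phi=u\cos\phi+w\sin\phi$ and $w_\phi=w\cos\phi-u\sin\phi$. For almost every $(Z,u,w)$, the plane spanned by $Zu$ and $Zw$ meets the normal cones of $\mathrm{conv}(\cv)$ of codimension at least two only at the origin. Hence, as $\phi$ runs through $[0,2\pi)$, the maximizer $v(Zu_\phi)$ moves along a cycle of edges $d=v^+-v^-$. This is the shadow path of the simplex method \cite{Borgwardt,KS}. The projected length of such an edge is
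\[
\ell(d)=\big(\innp{d,Zu}^2+\innp{d,Zw}^2\big)^{1/2}.
\]
Given $\theta>0$, we call $d$ \emph{steep} if $\ell(d)\ge\theta\norm d$, and we define
\[
G(Z)=\frac1{2\pi}\,\E_{u,w}\sum_{d\text{ steep}}\frac{dd^\top}{\ell(d)},
\]
where the sum runs over the cycle. The quantity $\tr G(G+S)^{-1}$ is a soft count of the directions in which $G$ exceeds $S$. The next theorem shows that this count can be proportional to $n$, although $Z$ has only $k$ columns.

\begin{theorem}\label{th:edges}
For every $C\ge1$ there is a constant $\Lambda=\Lambda(\alpha,C)$ such that the following holds for all large $s$, with $\theta=s^{-2C-5}$. Let $N$ be a polyhedral norm that satisfies \eqref{eq:john}. Suppose that $s^{-C}I\preceq S\preceq s^CI$ and that $S$ has $r\ge1$ eigenvalues that are at most $s^{-3}$. Then $Z\sim\cd_S$ and $G=G(Z)$ satisfy
\[
\E\tr G(G+S)^{-1}\ge\frac r\Lambda,\qquad
\E\tr G\le\beta:=kn+n\sqrt{\norm S},\qquad
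\E\norm Z_F^2\le s^4 .
\]
\end{theorem}

\begin{proof}
Until Step 5, replace $N$ in \eqref{eq:V} by its convolution with a smooth radial probability density supported in the ball of radius $\tau\le1/\sqrt n$. The new function, still called $N$, is convex and has bounded Hessian. It satisfies $\norm{\nabla N}\le\sqrt n$ and
\[
\innp{\nabla N(z),z}\ge N(z)-N(0)\ge\norm z-1 .
\]
Let $z_1,\dots,z_k$ be the columns of $Z$. The law of $Z$ is invariant under $Z\mapsto ZO$ for orthogonal $O$. Hence $Zu$ is distributed as $z_1$ for every unit vector $u$, and each column has conditional mean zero given the others. By Proposition~\ref{prop:bl}, its conditional covariance is at most $S^{-1}$. Define
\[
H(u)=\nabla^2N(Zu),\qquad A_w=\E_{u\perp w}H(u),\qquad B_w=k\,\E_u[\innp{u,w}^2H(u)].
\]

\textbf{Step 1: the radial derivative.}
Integration by parts gives $\E\innp{Z,\nabla V(Z)}=nk$. Dividing by $k$, we obtain
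\[
\rho:=\E\innp{\nabla N(z_1),z_1}=n-\E[z_1^\top Sz_1].
\]
In particular $\E\norm{z_1}\le n+1$. Moments of a norm under a log-concave law are comparable \cite{Borell}, so $\E\norm{z_1}^2=O(n^2)$ and $\E\norm Z_F^2\le s^4$. Expand $z_1^\top Sz_1$ in an eigenbasis of $S$. The $r$ small eigenvalues together contribute at most $s^{-3}\E\norm{z_1}^2\le1/4$ in expectation. Every other eigenvalue contributes at most $1$. Therefore $\rho\ge r-1/4$.

\textbf{Step 2: from the radial derivative to a trace.}
Differentiating twice along a great circle gives
\begin{equation}\label{eq:circle}
\frac{\mathrm d^2}{\mathrm d\phi^2}N(Zu_\phi)=(Zw_\phi)^\top H(u_\phi)Zw_\phi-\innp{\nabla N(Zu_\phi),Zu_\phi}.
\end{equation}
The left-hand side integrates to zero over $[0,2\pi]$. Averaging over $(Z,u,w)$ and using invariance gives $\rho=\E[z_1^\top A_{e_1}z_1]$. The matrix $A_{e_1}$ is positive semidefinite and does not depend on $z_1$. The Hessian of $V$ with respect to $z_1$ is $B_{e_1}+S$. Applying Proposition~\ref{prop:bl} conditionally on $z_2,\dots,z_k$, and using invariance again, we obtain
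\begin{equation}\label{eq:key}
r-\tfrac14\le\E\,\E_w\tr A_w(B_w+S)^{-1}.
\end{equation}
The next two steps show that $A_w$ is at most a constant times $B_w$, up to negligible errors.

\textbf{Step 3: truncation.}
Let $\chi(u,w)$ be the indicator of $(Zw)^\top H(u)Zw\ge\theta^2\tr H(u)$. Put
\[
H'(u)=H(u)\,\E_{w\perp u}\chi(u,w),\qquad H''=H-H',
\]
and form $A_w'$, $A_w''$ and $B_w'$ from these as above. Integration by parts and $\E\norm{Sz_1}^2\le\tr S$ give
\begin{equation}\label{eq:mass}
\E\tr H(e_1)=\E\innp{\nabla N(z_1),\nabla_{z_1}V}\le\sqrt n\,\big(k\sqrt n+\E\norm{Sz_1}\big)\le\beta .
\end{equation}
Condition on all columns except $z_2$, and let $h$ be a unit top eigenvector of $H(e_1)=\nabla^2N(z_1)$. If $\chi(e_1,e_2)=0$, then $|\innp{h,z_2}|\le\theta\sqrt n$. A probability density on $\rr$ is bounded by half of its total variation. The conditional density of $\innp{h,z_2}$ is therefore at most half the conditional mean of $|\innp{h,\nabla_{z_2}V}|$, which is at most $\frac12(k\sqrt n+\sqrt{\norm S})$. So $\chi(e_1,e_2)=0$ has conditional probability at most $\theta\beta$, and
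\begin{equation}\label{eq:bad}
\E\,\E_w\tr A_w''=\E\big[(1-\chi(e_1,e_2))\tr H(e_1)\big]\le\theta\beta^2\le4s^{-C-1}.
\end{equation}

\textbf{Step 4: comparing $A_w'$ with $B_w'$.}
Fix $Z$, and put $\xi=\sqrt n\norm Z_F$ and $g(u)=N(Zu)$. Let $\Delta$ be the spherical Laplacian. By the definition of $\chi$ and by \eqref{eq:circle},
\[
\norm{H'(u)}_F\le\tr H'(u)\le\theta^{-2}\psi(u),\qquad
\psi(u):=\frac{\Delta g(u)}{k-1}+\innp{\nabla N(Zu),Zu}.
\]
The function $g$ varies by at most $2\xi$, and the last inner product is at most $\xi$ in absolute value. Let $j\ge1$ and $1/t=j(j+k-2)\le(k-1)j^2$. Since $x\exp(-tx)\le1/(2t)$ for $x\ge0$, we get $\norm{\exp(t\Delta)\psi}_{L^2}\le2\xi j^2$. The operator $\exp(t\Delta)$ has a nonnegative kernel and multiplies $\mathcal H_j$ by $\exp(-1)$. Hence the degree-$j$ component $H_j'$ of $H'$ satisfies
\begin{equation}\label{eq:harm}
\big(\E_u\norm{H_j'(u)}_F^2\big)^{1/2}\le6\,\theta^{-2}\xi j^2 .
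\end{equation}

Let $m=\lceil12(5C+14)/\alpha\rceil$. Choose the polynomial $Q$ of degree less than $m$ for which $\int_1^2Q(x)P(x)\,\mathrm dx=P(0)$ for all polynomials $P$ of degree less than $m$. Let $\varphi_k$ be the density of $\sqrt k\innp{u,w}$ for uniform $u$. For large $k$, it is bounded below on $[1,2]$ by a positive absolute constant. Define
\[
p(t)=Q(\sqrt k\,t)/\varphi_k(\sqrt k\,t)\quad\text{if }\sqrt k\,t\in[1,2],\qquad p(t)=0\quad\text{otherwise}.
\]
Then $|p|\le\Lambda_0$ for a constant $\Lambda_0\ge1$ that depends only on $m$. Because of its support, $p(t)\le\Lambda_0kt^2$. Consequently
\begin{equation}\label{eq:dom}
A_w'\preceq\Lambda_0B_w'+R_w,\qquad R_w:=A_w'-\E_u[p(\innp{u,w})H'(u)].
\end{equation}
By Proposition~\ref{prop:fh}, $R=\sum_jc_jH_j'$ in $L^2$, where $c_j=P_j(0)-\E[p(t)P_j(t)]$. The choice of $Q$ gives $c_j=0$ for $j<m$. For $j\ge m$, the Cauchy--Schwarz inequality gives $|c_j|\le2\Lambda_0\binom{j+k-2}{j}^{-1/2}$. This binomial coefficient is at least $(k-1)^m/m!$, and it is at least $j^{16}/16!$ when $k\ge18$. Taking the geometric mean of these two bounds yields $|c_j|=O(k^{-m/4}j^{-4})$. Summing \eqref{eq:harm} over $j\ge m$ and using $\E\xi\le\sqrt n\,s^2$, we find
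\begin{equation}\label{eq:rem}
s^C\sqrt n\;\E\,\E_w\norm{R_w}_F=O\big(s^{5C+13}k^{-m/4}\big)=O(1/s).
\end{equation}

Now insert $A_w=A_w'+A_w''$ and \eqref{eq:dom} into \eqref{eq:key}. We have $(B_w+S)^{-1}\preceq(B_w'+S)^{-1}\preceq s^CI$, so \eqref{eq:bad} and \eqref{eq:rem} give
\[
r-\tfrac14\le\Lambda_0\,\E\,\E_w\tr B_w'(B_w'+S)^{-1}+O(1/s).
\]
The map $B\mapsto\tr B(B+S)^{-1}=n-\tr S(B+S)^{-1}$ is concave, and $\E_wB_w'=\E_uH'(u)=:G_\tau$. Jensen's inequality therefore gives $\E\tr G_\tau(G_\tau+S)^{-1}\ge r/(2\Lambda_0)$. Also $\E\tr G_\tau\le\beta$, by \eqref{eq:mass}.

\textbf{Step 5: removing the smoothing.}
None of the bounds above depends on $\tau$. We can write
\[
G_\tau=\E_{u,w}\,\frac1{2\pi}\int_0^{2\pi}\chi(u_\phi,w_\phi)H(u_\phi)\,\mathrm d\phi ,
\]
and by \eqref{eq:circle} the inner average has trace at most $\theta^{-2}\xi$. Fix a generic $(Z,u,w)$ and let $\tau\to0$. Eventually $H(u_\phi)$ vanishes except near the angles at which the maximizer changes. Near the angle of an edge $d=v^+-v^-$, the original norm equals $\innp{v^-,z}+\max\{0,\innp{d,z}\}$. There $H(u_\phi)=dd^\top\varrho_\tau(\innp{d,Zu_\phi})$, where $\varrho_\tau$ is a probability density that concentrates at $0$. The derivative of $\innp{d,Zu_\phi}$ is $\innp{d,Zw_\phi}$, which equals $\ell(d)$ at that angle. Hence the integral converges to $\sum_{d\text{ steep}}dd^\top/\ell(d)$.

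By dominated convergence, $G_\tau\to G$ for almost every $Z$. The ratio between the smoothed and the original density of $Z$ tends to $1$ uniformly. So all three bounds pass to the limit, with $\Lambda=2\Lambda_0$.
\end{proof}

\subsection{Implementation in small memory}

We next collect three subroutines. The first handles matrices that are too large to store. It combines Chinese remaindering with the trace method of Csanky \cite{Csanky}; see \cite{LNY} for much faster linear algebra in linear space.

\begin{lemma}\label{lem:linalg}
Let $M\succ0$ have eigenvalues in $[2^{-O(b)},2^{O(b)}]$, and suppose that a deterministic routine returns any rounded entry of $M$ on request. There is a fixed matrix $T$ with short dyadic entries and $\norm{T^\top MT-I}\le1/10$, any entry of which can be computed with polynomially many requests and $O(s)$ additional bits.
\end{lemma}

\begin{proof}
Round $M$ to a symmetric matrix $\tilde M$, and let $\tilde M_j$ be its leading $j\times j$ submatrix. Consider the upper triangular matrix with entries
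\[
\tilde T_{ij}=\mathrm{adj}(\tilde M_j)_{ij}\big/\big(\det\tilde M_j\det\tilde M_{j-1}\big)^{1/2},\qquad i\le j .
\]
It satisfies $\tilde T^\top\tilde M\tilde T=I$, and we let $T$ be its rounding. It thus suffices to compute determinants of matrices $A$ of order at most $n$ with $O(b)$-bit integer entries. Such a determinant has $O(s)$ bits. Modulo a prime $p>n$, it is obtained from $\tr A,\dots,\tr A^n$ by Newton's identities. These traces are found by repeatedly multiplying unit vectors by $A$ modulo $p$, which takes $O(n\log p)$ bits. We run through the first $O(s)$ primes above $n$ and combine the residues one at a time.
\end{proof}

The second subroutine samples from log-concave distributions.

\begin{proposition}[Applegate and Kannan \cite{AK}]\label{prop:ak}
Let $V$ be convex and $L_V$-Lipschitz on $[-B,B]^m$, and divide this cube into cells of side $h\le1/(mL_V)$. Give each cell the weight $\exp(-V)$, evaluated at its center. From any start, the lazy Metropolis walk between adjacent cells comes within total variation $\eta$ of its stationary law in $\mathrm{poly}(m,B/h,\log(1/\eta))$ steps.
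\end{proposition}

\begin{lemma}\label{lem:sample}
Let $V$ be convex on $\rr^m$, with $m$ polynomial. Suppose that the law with density proportional to $\exp(-V)$ has polynomial second moment, and that $V$ has polynomial Lipschitz constant on every centered cube of polynomial side. Then the rounding of a sample from this law can be produced, up to any inverse polynomial total variation, with $O(mb)$ additional bits. This takes polynomially many estimates of $V$, each with inverse polynomial error and failure probability.
\end{lemma}

\begin{proof}
Choose $B$ by Markov's inequality so that the cube carries nearly all the mass. Choose a dyadic $h$ so that the density is nearly constant on each cell. Run the walk of Proposition~\ref{prop:ak} and return the rounding of a uniform point of the final cell. The accuracy of the estimates can be fixed after the number of steps, so the errors in the transition probabilities add up to as small an inverse polynomial as we wish.
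\end{proof}

The third subroutine is Algorithm~\ref{alg:edge}. We must check that $O(b)$ digits suffice to isolate a single edge, although there may be exponentially many edges. For this we use the winner-gap argument of smoothed analysis \cite{RT}. For a set $\cf$ of edges, let
\[
W(\cf)=\frac1{2\pi}\,\E_{u,w}\sum_{d\in\cf,\ d\text{ steep}}\ell(d).
\]

\begin{lemma}\label{lem:edge}
Let $N$ be an input of Algorithm~\ref{alg:sketch}. Let $S$ satisfy the assumptions of Theorem~\ref{th:edges} in John coordinates, and let $\eta$ be inverse polynomial. The precision can be chosen so that $Z\sim\cd_S$ has the following property with probability at least $1-2s^{-2}$. For every $\cf$, Algorithm~\ref{alg:edge} applied to the rounding of $Z$ returns a nonzero multiple of an edge of $\cf$ with probability at least $W(\cf)/(5s^4)-\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $\norm Z_F\le s^3$ in John coordinates. It has probability at least $1-s^{-2}$. Write $p=Zu$ and $q=Zw$. On $\mathcal E$ we have $|\innp{v,q}|\le s^4$ for all $v\in\cv$.

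Call $z$ \emph{$\xi$-degenerate} if the points $v\in\cv$ with $\innp{v,z}\ge N(z)-\xi$ are not collinear. We first bound the probability that $z_1$ is $\xi$-degenerate, working in the input coordinates. Three non-collinear points of $\cv$ remain non-collinear on some pair $(i,j)$ of coordinates. Since their coordinates are short, they span a triangle of area at least $2^{-O(b)}$ there.

Fix all entries of $Z$ except entries $i$ and $j$ of $z_1$. Group the points of $\cv$ by the value of $(v_i,v_j)$, and keep the largest function $\innp{v,z_1}$ in each group. This leaves $2^{O(b)}$ affine functions of the two free entries. Three of them with non-collinear gradients are within $\xi$ of each other only on a set of area $2^{O(b)}\xi^2$. On $\mathcal E$, the conditional density of the two entries is polynomially bounded, because $V$ has polynomial Lipschitz constant within distance $1$ of $\mathcal E$. A union bound gives
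\[
\Pr(\mathcal E\text{ holds and }z_1\text{ is $\xi$-degenerate})\le2^{O(b)}\xi^2 .
\]

The event $\mathcal E$ is rotation invariant, and $p+tq$ is distributed as $\sqrt{1+t^2}\,z_1$. On $\mathcal E$, if $p+tq$ is $\xi$-degenerate and $|t'-t|\le\xi$, then $p+t'q$ is $3s^4\xi$-degenerate. Take a union bound over $O(1/\xi)$ values of $t'$. The probability that $\mathcal E$ holds and that $\{p+tq:|t|\le1\}$ contains a $\xi$-degenerate point is then at most $2^{O(b)}\xi$. Choose $\xi=2^{-O(b)}$ to make this at most $\eta s^{-2}$. With probability at least $1-2s^{-2}$, the block $Z$ then satisfies $\mathcal E$ and the conditional probability of such a point is at most $\eta$. Fix such a $Z$.

Say that a steep edge $d=v^+-v^-$ is \emph{hit} if the maximizer crosses it at a point $p+t_dq$ with $|t_d|\le1/2$, and $\zeta$ lies in the middle half of $[\innp{v^-,q},\innp{v^+,q}]$. At most one edge is hit. Given the plane of $u$ and $w$, the angle $\phi$ of each edge is uniform, and $\innp{d,q}=\ell(d)\cos\phi$. Hence an edge of $\cf$ is hit with probability
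\[
\frac{W(\cf)}{4s^4}\int_{|\phi|\le\arctan(1/2)}\cos\phi\,\mathrm d\phi\ \ge\ \frac{W(\cf)}{5s^4}.
\]

Suppose that $d$ is hit and that $p+t_dq$ is not $\xi$-degenerate. The convex function $N(p+tq)-\zeta t$ is minimized at $t_d$. Its slopes on both sides have absolute value at least $\innp{d,q}/4$, which is at least $2^{-O(b)}$ by steepness. The bisection always brackets a minimizer over $[-1,1]$ of the rounded version of this function. With enough digits and steps, $t^-$ and $t^+$ are therefore so close to $t_d$ that both final answers are $\xi$-optimal at $p+t_dq$. They then lie on the line through $v^-$ and $v^+$. Both endpoints have moved, so the two answers fall on different sides of the test and are distinct. Their difference is a nonzero multiple of $d$.
\end{proof}

\subsection{Size and quality of the sketch}

We can now analyze Algorithm~\ref{alg:sketch}. The essential feature of the next statement is that $\kappa_0$ does not depend on $\kappa$. This is what will allow each sketch to be discarded once the next one has been built. Accepted directions are counted with a determinant, as in online row sampling \cite{CMP}.

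\begin{theorem}\label{th:sketch}
Algorithm~\ref{alg:sketch} makes polynomially many oracle calls and uses $O(s^{1+\alpha})$ bits. With probability at least $1-2^{-s}$, it returns a sketch whose matrix satisfies
\[
N(z)/\kappa_0\le\norm z_M\le\kappa_0N(z)\qquad\text{for all }z\in\rr^n .
\]
\end{theorem}

\begin{proof}
The distribution $\cd_S$ and the quantities tested by the algorithm do not depend on the choice of linear coordinates, so we analyze it in John coordinates. There the identity matrix of the input coordinates lies between $\kappa^{-2}I$ and $nI$, and Line~\ref{line:scale} ensures that $1/s\le\norm d\le1$. Choose a constant $C$ such that the initial $S$ is at least $s^{-C}I$ and $U_J\le s^C$. Take $\Lambda$ and $\theta$ from Theorem~\ref{th:edges}. We show that after phase $i$,
\begin{equation}\label{eq:inv}
S\preceq U_iI,\qquad\text{and at most $r_i$ eigenvalues of $S$ are at most $s^{-3}$.}
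\end{equation}
This holds for $i=0$. Assume it for $i-1$.

\textbf{Few directions are accepted.}
After the multiplication by $\Gamma_i$, all but at most $r_{i-1}$ eigenvalues exceed $\Gamma_is^{-3}$. Suppose that $S'$ contains $a\le s^2$ directions accepted in this phase. Together they add a matrix of norm at most $s^2\omega_i=\Gamma_is^{-4}$, so $S'\preceq U_iI$. Each acceptance at least doubles the determinant. Therefore
\[
2^a\le(1+1/s)^n\,(1+s^{2C})^{r_{i-1}},\qquad\text{so}\qquad a=O(1+r_{i-1}\log s).
\]
In particular, $a$ never reaches $s^2$. Each kept block accounts for $q_i$ directions, so the phase keeps $O(k\log s)$ blocks.

\textbf{Trials succeed while directions are missing.}
Suppose that $S$ has $r>r_i$ eigenvalues that are at most $s^{-3}$. Since $\tr G(G+S)^{-1}\le n$, Theorem~\ref{th:edges} shows that this trace is at least $r/(2\Lambda)$ with probability at least $1/(2\Lambda s)$. Subtract the probabilities that $\tr G>s^2\beta$, that the conclusion of Lemma~\ref{lem:edge} fails, and that the sampler errs. With probability at least $s^{-2}$, the trial uses the rounding of a block that satisfies that conclusion and
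\[
\tr G(G+S)^{-1}\ge\frac r{2\Lambda},\qquad\tr G\le s^2\beta\le2s^4\sqrt{U_i}.
\]
Fix such a block. Suppose that the trial has accepted $a<q_i$ directions so far, so that $a<r/(4\Lambda)$. Write $S'=S+E$, where $E\succeq0$ has rank at most $a$. Then
\[
\tr G(G+S)^{-1}\le\tr(G+E)(G+E+S)^{-1}\le\tr G(S')^{-1}+a ,
\]
and hence $\tr G(S')^{-1}\ge1/(4\Lambda)$. Let $\cf$ be the set of edges with $d^\top(S')^{-1}d\ge2s^2\norm d^2/\omega_i$. Every nonzero multiple of such an edge passes the test in Line~\ref{line:test}. Splitting the sum that defines $G$ according to membership in $\cf$ gives
\[
\frac1{4\Lambda}\le\tr G(S')^{-1}\le\frac{2s^2}{\omega_i}\tr G+s^C\theta^{-2}W(\cf)\le\frac4s+s^C\theta^{-2}W(\cf).
\]
So $W(\cf)\ge\theta^2s^{-C}/(8\Lambda)$. Take $\eta=\theta^2s^{-C-4}/(80\Lambda)$ in Lemma~\ref{lem:edge}. Then the next step accepts a direction with probability at least $\eta$. With polynomially many steps, the trial reaches $q_i$ acceptances with probability at least $1/2$.

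Thus every trial succeeds with probability at least $s^{-2}/2$ as long as \eqref{eq:inv} fails. Only $O(k\log s)$ trials can succeed, and $S$ never decreases. After polynomially many trials, \eqref{eq:inv} therefore holds except with probability $2^{-s}/J$.

\textbf{The output.}
Since $r_J<1$, the final matrix satisfies $s^{-3}I\preceq S\preceq U_JI$. The term removed in the last line is at most $s^{-3}I/2$. So $s^{-3}I/2\preceq M\preceq U_JI$, and \eqref{eq:john} gives the claimed inequalities.

\textbf{Resources.}
The sketch has $O(k\log s)$ blocks and $O(n\log s)$ triples. It takes $O(sk^2\log s)=O(s^{1+\alpha})$ bits. Blocks are drawn by Lemma~\ref{lem:sample}, with $\E_uN(Zu)$ estimated by an empirical mean. Line~\ref{line:test} applies Lemma~\ref{lem:linalg} to $S'$ and evaluates $\omega_i\norm{T^\top d}^2$. For Line~\ref{line:scale}, note that $1/N^*(d)=\min\{N(z):\innp{d,z}=1\}$. In the input coordinates, $O(\kappa^4)$ projected subgradient steps find this value within a factor of two, using $O(s)$ bits.
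\end{proof}

\section{Convergence Guarantees}

We now minimize a function $\Phi(y)=\max_{(a,a_0)\in\mathcal A}(\innp{a,y}+a_0)$. We assume that all coefficients are integers of absolute value at most $2^b$, and that $\Phi$ has a minimizer $y^*$ with $\norm{y^*}_\infty\le2^b$. Put $Q=n2^{b+2}$ and replace $\Phi$ by $\max\{\Phi(y),Q(\norm y_\infty-Q)\}$. This does not decrease the function or change its value at $y^*$. It makes the level set $\{\Phi\le Q^2\}$ equal to the cube $[-2Q,2Q]^n$.

Given a level $\lambda_t$ and a point $y_t$ with $\Phi(y_t)<\lambda_t$, let $K_t=\{\Phi\le\lambda_t\}$. The gauge of $K_t-y_t$ and its symmetrization are
\[
\gamma_t(z)=\max_{(a,a_0)\in\mathcal A}\frac{\innp{a,z}}{\lambda_t-a_0-\innp{a,y_t}},\qquad N_t(z)=\max\{\gamma_t(z),\gamma_t(-z)\}.
\]
Algorithm~\ref{alg:centers} follows the centroids of the level sets, as in the randomized methods of \cite{BV,DSP}. Where those methods keep a matrix or many sample points, it keeps a sketch. Let $c=(12n+12)\kappa_0$.

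\begin{algorithm}[H]\footnotesize
\caption{Sketched method of centers}\label{alg:centers}
\begin{algorithmic}[1]
\State $y_0\gets0$, $\lambda_0\gets Q^2$, $T_0\gets2QI$
\For{$t=0$ \textbf{to} $\dotsc$}
\State Find a short dyadic $y_{t+1}$ with $N_t(y_{t+1}-\bar y_t)\le1/(2n+2)$, where $\bar y_t$ is the centroid of $K_t$ \label{line:centroid}
\State \textbf{if} $(2n+3)(\lambda_t-\Phi(y_{t+1}))\le2^{-b}$ \textbf{then} \Return $y_{t+1}$
\State Choose a short dyadic $\lambda_{t+1}$ in the middle third of $[\Phi(y_{t+1}),\lambda_t]$
\State Run \texttt{Sketch} on $z\mapsto N_{t+1}(cT_tz)$, and replace each block $Z$ by $cT_tZ$ \label{line:sketch}
\State Let $T_{t+1}$ be the implicit matrix of Lemma~\ref{lem:linalg} for the resulting sketch of $N_{t+1}$
\State Delete the sketch of $N_t$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:polyhedral}
For every fixed $\alpha\in(0,1)$, there is a randomized algorithm that, given a PO for a function $\Phi$ as above, finds $y$ with $\Phi(y)\le\min\Phi+2^{-b}$ with probability at least $1-2^{-b}$. It makes $(nb)^{O(1)}$ oracle calls and uses $O((nb)^{1+\alpha})$ bits of memory.
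\end{theorem}

\begin{proof}
We show that Algorithm~\ref{alg:centers} maintains
\begin{equation}\label{eq:outer}
y_t+\frac{K_t-K_t}{6n+6}\subseteq K_t,\qquad
\frac{\norm z}{2\kappa_0}\le N_t(T_tz)\le2\kappa_0\norm z ,
\end{equation}
provided that its randomized steps succeed. Both statements hold for the initial cube.

\textbf{Progress.}
The centroid of a convex body satisfies $K_t-K_t\subseteq(n+1)(K_t-\bar y_t)$. The unit ball of $N_t$ is contained in $K_t-K_t$. So Line~\ref{line:centroid} gives
\begin{equation}\label{eq:deep}
y_{t+1}+\frac{K_t-K_t}{2n+2}\subseteq K_t .
\end{equation}
In particular $y_{t+1}+(y_{t+1}-y^*)/(2n+2)\in K_t$, and convexity yields
\[
\lambda_t-\Phi(y_{t+1})\ge\frac{\lambda_t-\Phi(y^*)}{2n+3}.
\]
Hence the stopping test is correct. When the test fails, $\lambda_t-\Phi(y^*)$ is multiplied by at most $1-1/(6n+9)$. So there are $O(s)$ iterations.

\textbf{The invariants.}
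By convexity, $K_{t+1}\supseteq y_{t+1}+\frac13(K_t-y_{t+1})$. Together with \eqref{eq:deep}, this gives
\[
\frac{K_t-K_t}{6n+6}\subseteq K_{t+1}-y_{t+1}\subseteq K_t-K_t ,
\]
and the first invariant follows because $K_{t+1}\subseteq K_t$. The unit balls of $\gamma_t$, $N_t$ and $N_{t+1}$ all lie between $(K_t-K_t)/(6n+6)$ and $K_t-K_t$. So these three functions agree within a factor $6n+6$. The norm in Line~\ref{line:sketch} is therefore a valid input with $\kappa=c^2$, the same value in every iteration. Theorem~\ref{th:sketch} and Lemma~\ref{lem:linalg} give the second invariant.

\textbf{Precision.}
Each $K_t$ lies in the initial cube. By the stopping test, $\lambda_t-\Phi(y_t)\ge2^{-O(b)}$, so $K_t$ contains a ball of radius $2^{-O(b)}$ around $y_t$. Thus $N_t$ agrees with the Euclidean norm within a factor $2^{O(b)}$, uniformly in $t$. A fixed number $O(b)$ of digits therefore suffices for $y_t$, $\lambda_t$ and $T_t$. These determine the bit lengths of the input to \texttt{Sketch}, so bit lengths do not grow with $t$.

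\textbf{Subroutines.}
For a short dyadic $z\ne0$, the ratios that define $\gamma_t(z)$ are short, so distinct ones differ by at least $2^{-O(b)}$. For $g>0$, we have $\gamma_t(z)>g$ if and only if $\Phi(y_t+z/g)>\lambda_t$. In that case the PO returns a piece whose ratio exceeds $g$. Hence $O(b)$ bisection steps on $g$ find an exact maximizer. This gives deterministic oracles for $\gamma_t$ and $N_t$.

For Line~\ref{line:centroid}, integration over the level sets of $\gamma_t$ shows that the density proportional to $\exp(-\gamma_t)$ has mean $(n+1)(\bar y_t-y_t)$. By \eqref{eq:outer}, Lemma~\ref{lem:sample} applies to $V(z)=\gamma_t(T_tz)$. We average polynomially many samples, truncated at a polynomial radius. By Chebyshev's inequality, this achieves the required accuracy with any inverse polynomial failure probability.

\textbf{Resources.}
After Line~\ref{line:sketch}, the blocks are stored in the original coordinates. The new sketch is evaluated from these blocks, its triples, $y_{t+1}$, $\lambda_{t+1}$ and the PO. It does not refer to $T_t$ or to any earlier sketch. So at most two sketches are in memory at a time, and subroutines are nested to constant depth. This proves the bounds on calls and memory.

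A run succeeds with probability at least $1/2$. We perform $b$ independent runs, abort any that exceeds its budget, and keep the point with the smallest value.
\end{proof}

\begin{remark}
Theorem~\ref{th:polyhedral} is consistent with the lower bounds of \cite{MSSV,BZJ1,CP}, which are polynomial in $n$. The superpolynomial bound of \cite{Blanchard} concerns a separation oracle for a set in which no point is known. Our algorithm always holds an interior point of the current level set, and can question the same gauge again whenever it needs to. Thus, in almost linear memory, minimizing a polyhedral function is easier than the general feasibility problem.
\end{remark}

\subsection{Projections from a linear minimization oracle}

Let $\Pi$ denote the Euclidean projection onto $\cx$.

\begin{theorem}\label{th:projection}
Suppose that the vertices of $\cx$ lie in $\mathbb Z^n\cap[-2^b,2^b]^n$, and let $\norm p_\infty\le2^b$. With probability at least $1-2^{-b}$, a point within distance $2^{-b}$ of $\Pi(p)$ can be computed with $(nb)^{O(1)}$ LMO calls and $O((nb)^{1+\alpha})$ bits of memory.
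\end{theorem}

\begin{proof}
Let $h=2^{-2b-3}$. Since $\Pi$ is $1$-Lipschitz, rounding $p$ to $h\mathbb Z^n$ changes $\Pi(p)$ by at most $\sqrt n\,h$. Let $\sigma(y)=\max_{x\in\cx}\innp{x,y}$. The function $\sigma(y)+\frac12\norm{y-p}^2$ is $1$-strongly convex and is minimized at $y^*=p-\Pi(p)$. On the unit ball around $y^*$, it agrees with the convex function
\[
\Psi(y)=\sigma(y)+\sum_{i=1}^n\ \max_{|g|\le2^{b+1}}\big(g(y_i-p_i)-g^2/2\big).
\]
Hence $\Psi(y)-\Psi(y^*)\ge\frac12\min\{1,\norm{y-y^*}^2\}$. Restricting $g$ to $h\mathbb Z$ gives a polyhedral function $\hat\Psi$ with $0\le\Psi-\hat\Psi\le nh^2/8$. So every $h^2$-minimizer of $\hat\Psi$ lies within $2\sqrt n\,h$ of $y^*$. The function $2h^{-2}\hat\Psi$ has integer coefficients of $O(b)$ bits, and one LMO call implements its PO. Apply Theorem~\ref{th:polyhedral}, with a constant multiple of $b$, and return $p-y$. The total error is at most $3\sqrt n\,h\le2^{-b}$.
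\end{proof}

\begin{corollary}\label{cor:sfm}
Let $F$ be an integer-valued submodular function on $n$ elements with $|F|\le2^b$. With probability at least $1-2^{-b}$, an exact minimizer of $F$ can be found with $(nb)^{O(1)}$ evaluations and $O((nb)^{1+\alpha})$ bits of memory.
\end{corollary}

\begin{proof}
Normalize $F(\emptyset)=0$. The base polytope of $F$ has integer vertices of $O(b)$ bits, and the greedy algorithm is an LMO for it. Let $x^*$ be its minimum-norm point. By Fujishige's theorem \cite{Fujishige}, the set $\{i:x_i^*<0\}$ minimizes $F$, and every set $A=\{i:x_i^*\le t\}$ satisfies $\sum_{i\in A}x_i^*=F(A)$. So each $x_i^*$ is rational with denominator at most $n$. Computing $x^*=\Pi(0)$ to accuracy $1/(3n)$ therefore determines all signs.
\end{proof}

\subsection{Generalized self-concordant objectives}

We return to Problem~\eqref{prob:main}. Following \cite{ST}, a closed convex function $f$ that is $C^3$ on its open domain is \emph{$(M_f,\nu)$ generalized self-concordant} if
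\[
|\innp{\mathrm D^3f(x)[w]u,u}|\le M_f\norm u_{\nabla^2f(x)}^2\norm w_{\nabla^2f(x)}^{\nu-2}\norm w^{3-\nu}
\]
for all $x\in\mathrm{dom}(f)$ and all $u,w$. Given $x_0\in\cx\cap\mathrm{dom}(f)$, let $\cl_0=\{x\in\cx:f(x)\le f(x_0)\}$. The linear rates of \cite{CBP} assume that $\nu\ge2$ and that $\mathrm{dom}(f)$ contains no line. These assumptions imply that $\mu I\preceq\nabla^2f\preceq LI$ on $\cl_0$ for some $0<\mu\le L$, and we take such bounds as given. Put $\rho=1/(2M_f(2L)^{\nu/2-1})$.

\begin{theorem}\label{th:gsc}
Let $f$ be as above, let $\cx$ be as in Theorem~\ref{th:projection}, and let $x^*$ solve Problem~\eqref{prob:main}. Increase $b$ if necessary so that
\[
2^b\ge\max\{L/\mu,\ 1/\rho,\ 1/\varepsilon,\ \norm{\nabla f(x_0)}/L\}.
\]
With probability at least $1-2^{-b}$, a point $x\in\mathrm{dom}(f)$ with $\norm{x-x^*}\le\varepsilon$ can be computed with $O(bL/\mu)$ FOO calls, $(L/\mu)(nb)^{O(1)}$ LMO calls and $O((nb)^{1+\alpha})$ bits of memory.
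\end{theorem}

\begin{proof}
Move at unit speed along a ray that starts in $\cl_0$. As long as $\nabla^2f\preceq2LI$, the logarithmic derivative of $u^\top\nabla^2f\,u$ is at most $1/(2\rho)$ in absolute value. Within distance $\rho$, the Hessian therefore changes by a factor of at most $\exp(1/2)<2$. The ray cannot leave the domain within this distance, since $f$ stays bounded along it and tends to infinity at the boundary of the domain. So $\frac\mu2I\preceq\nabla^2f\preceq2LI$ on the convex $\rho$-neighborhood of $\cl_0$. On this neighborhood, the map
\[
P(x)=\Pi\big(x-\nabla f(x)/(2L)\big)
\]
is $(1-\mu/(4L))$-Lipschitz and fixes $x^*$.

The map $P$ also sends $\cl_0$ into itself. Indeed, let $x\in\cl_0$ and $d=P(x)-x\ne0$, so that $\innp{\nabla f(x),d}\le-2L\norm d^2$. Let $\gamma$ be the largest number in $[0,1]$ with $x+\gamma d\in\cl_0$. Then $\gamma>0$, and $L$-smoothness on $\cl_0$ gives $f(x+\gamma d)<f(x)$. By continuity, $\gamma=1$.

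Iterate $P$ from the rounding of $x_0$, computing each step by Theorem~\ref{th:projection} with error at most $\frac{\mu}{8L}\min\{\rho,\varepsilon\}$. By induction, the computed iterates stay within $\frac12\min\{\rho,\varepsilon\}$ of the exact iterates, which lie in $\cl_0$. The exact iterates come within $\varepsilon/2$ of $x^*$ after $O(bL/\mu)$ steps. All points to be projected have norm $2^{O(b)}$. A constant multiple of $b$ in Theorem~\ref{th:projection} thus suffices both for the accuracy and for a union bound over the steps.
\end{proof}

Unlike an FW iterate, the output is not accompanied by a decomposition into vertices. It is guaranteed only to lie within $\varepsilon$ of $x^*$, and so may lie slightly outside $\cx$.

\section*{Conclusion}

Polyhedral convex functions can be minimized, and polytopes given by an LMO can be projected onto, with polynomially many oracle calls and almost linear memory. For generalized self-concordant objectives, this gives high-accuracy solutions with no active set and no dependence on the pyramidal width. Polyhedrality is needed to read curvature off the exact difference of two oracle answers, and the case of arbitrary convex functions with real-valued oracles remains open. It is also open whether randomization can be avoided, and how small the number of calls can be made.

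\end{document}
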